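\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}{Setting}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\rv}{{\rm v}}
\newcommand{\rh}{{\rm h}}

\title{The mode-wise Batchelor law for the Pierrehumbert flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
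We prove Batchelor's law for individual Fourier modes of a passive scalar stirred by the Pierrehumbert flow and driven by a deterministic, time-periodic source. For uniform phases and every shear amplitude, we find the exact asymptotics of $\E|\hat\varphi(k)|^2$ as $|k|\to\infty$, uniformly in the diffusivity. For general phase densities and zero diffusivity, we find the exact constant in the cumulative law, and prove the mode-wise law up to constants when the density is bounded below. We also obtain the optimal exponent in the sparsity estimate of Blumenthal and Cooperman.

\bigskip
\noindent\textbf{2020 Mathematics Subject Classification:} Primary 35Q49, 76F25; Secondary 37H15, 60K05.
\end{abstract}

\section{Introduction}

A scalar on $\T^2$, stirred by an incompressible velocity field $u$ and fed by a mean-zero source $S$, obeys
\begin{equation}\label{eq:AD}
\partial_t\varphi+u\cdot\nabla\varphi=\kappa\Delta\varphi+S .
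\end{equation}
For smooth chaotic $u$, Batchelor \cite{Bat} predicted that in a statistically steady state
\begin{equation}\label{eq:batch}
\E|\hat\varphi(k)|^2\approx|k|^{-2},\qquad 1\ll|k|\ll\kappa^{-1/2}.
\end{equation}
The existing theorems concern sums of \eqref{eq:batch} over many modes. With a white-in-time source, the law is known over balls \cite{BBPS} and over annuli of fixed width \cite{CR}. With a deterministic source, the law over balls was proved by Liss and Mattingly \cite{LM} for sawtooth shears, and by Blumenthal and Cooperman \cite{BC} for the Pierrehumbert flow \cite{Pie}. Both papers take $\kappa=0$ and a large shear amplitude.

The paper \cite{BC} also proves \emph{sparsity}: a wide cone of wavenumbers carries only a small fraction of the Fourier mass. For perturbed cat maps this effect is strong enough to make \eqref{eq:batch} false \cite{BH}. To our knowledge, \eqref{eq:batch} has not previously been proved for any flow; see \cite[Section 1.1]{LM}.

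For the Pierrehumbert flow we establish:
\begin{itemize}
\item[(i)] the mode-wise law \eqref{eq:batch} at every amplitude, with its exact prefactor and dissipative cutoff, for uniformly distributed phases;
\item[(ii)] the cumulative law with its exact constant, and mode-wise bounds, at every amplitude, for general phase densities; and
\item[(iii)] the optimal sparsity exponent at large amplitude.
\end{itemize}
For this flow, then, sparsity affects only the angular prefactor in \eqref{eq:batch}. The exponent is $-2$ in every direction.

\subsection{Setting}

\paragraph{Notation.} Let $\T=\R/\Z$, $e_k(x)=e^{2\pi ik\cdot x}$, $\Z^2_*=\Z^2\setminus\{0\}$ and $\R^2_*=\R^2\setminus\{0\}$. All scalars have mean zero. We put $\|g\|_{H^r}^2=\sum_{k\ne0}|k|^{2r}|\hat g(k)|^2$ and write $\|\cdot\|$ for the $L^2$ norm. The Fourier projection onto a set $E$ is $\Pi_E$, and
\[
B_R=\{|k|<R\},\qquad \Cc_\Theta=\{|k_2|<\Theta|k_1|\}.
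\]

\paragraph{Basic assumptions: vector field.} Fix $L>0$ and a profile $\psi:\T\to\R$. Let the phases $\omega^1_n,\omega^2_n$, $n\in\Z$, be IID with density $p\in L^\infty(\T)$, and set
\[
u(t,x)=\begin{cases}(0,\,L\psi(x^1+\omega_n^1)),&t\in[2n-2,2n-1),\\ (L\psi(x^2+\omega_n^2),\,0),&t\in[2n-1,2n).\end{cases}
\]
We always assume (ND) below. We assume (AP) only where stated.
\begin{itemize}
\item[(ND)] $\psi\in C^3(\T)$, and the zeros of $\psi''$ are simple.
\item[(AP)] For each $\theta\in\T\setminus\{0\}$, the set $\{y:\psi'(y+\theta)=\psi'(y)\}$ has measure zero.
\end{itemize}
Both hold for $\psi=\sin(2\pi\cdot)$. For analytic $\psi$, (AP) says exactly that the least period is $1$. We work in two settings, with $L>0$ arbitrary in each.

\begin{setting}[Uniform phases]\label{set:U} $p\equiv1$ and $\kappa\in[0,1]$.\end{setting}
\begin{setting}[General phases]\label{set:G} $p\in L^\infty$, $\psi\in C^\infty$ and $\kappa=0$.\end{setting}

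\paragraph{Basic assumptions: driven passive scalar.} The source is deterministic and $2$-periodic in time:
\[
S=f(t,x)+\sum_n\delta_{2n}(t)f_0(x),\qquad f\in L^1([0,2];H^1),\quad f_0\in H^1 .
\]
Write $\varphi_n$ for the scalar at time $2n$, just after the kick. Then
\[
\varphi_n=\Sc_n\varphi_{n-1}+b_n,
\]
where $\Sc_n$ is the unforced propagator over the $n$th cycle and $b_n$ is the input during that cycle. The pairs $(\Sc_n,b_n)$ are IID, and we drop the index for a generic one. Put $\Sc_{i,j}=\Sc_j\cdots\Sc_{i+1}$.

\begin{proposition}\label{prop:stat}
In either setting there is a unique $\bar\varphi\in L^2$ with $\E[\Sc\bar\varphi+b]=\bar\varphi$. For some $s>0$, the chain $(\varphi_n)$ has a unique stationary law on $H^{-s}$, and this law attracts all initial data. It is the law of
\begin{equation}\label{eq:stat}
\varphi=\bar\varphi+\sum_{n\le0}\Sc_{n,0}\,\eta_n,\qquad \eta_n:=\Sc_n\bar\varphi+b_n-\bar\varphi .
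\end{equation}
\end{proposition}

From now on $\varphi=\varphi^\kappa$ is this stationary scalar. The \emph{flux} is $\chi:=\E\|\eta\|^2$, evaluated at $\kappa=0$.

\begin{proposition}\label{prop:flux}
We have $\chi=0$ if and only if $f(t,\cdot)$ depends only on $x^1$ for a.e.\ $t\in(0,1)$, depends only on $x^2$ for a.e.\ $t\in(1,2)$, and $f_0+\int_0^2f\dif t=0$. In particular, $\chi>0$ for every nonzero pure kick ($f=0$) and every nonzero steady source ($f_0=0$, $f=f(x)$).
\end{proposition}

\subsection{Statement of results}

\paragraph{(I) Batchelor's law.} Let $\Lambda$ be the top Lyapunov exponent, per cycle, of the Lagrangian flow. We will see that $\Lambda>0$. For uniform phases, the flow acts on wavevectors by IID copies of
\[
A=\begin{pmatrix}1&0\\-a_2&1\end{pmatrix}\begin{pmatrix}1&-a_1\\0&1\end{pmatrix},
\]
where $a_1,a_2$ are independent copies of $a=L\psi'(Y)$ and $Y$ is uniform on $\T$. The chain $\theta\mapsto A\theta/|A\theta|$ on $S^1$ has a unique even stationary law, the Furstenberg measure. This law has a continuous, strictly positive density $\rho$ (Lemma \ref{lem:matrix}).

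\begin{letteredtheorem}\label{thm:A}
Assume Setting \ref{set:U} and (AP). There is a continuous function $\Dc:\R^2\to(0,1]$, depending only on $L\psi$, with $\Dc(0)=1$ and $\Dc(\xi)\le e^{-c|\xi|^2}$, such that
\[
\lim_{|k|\to\infty}\ \sup_{0\le\kappa\le1}\left|\,|k|^2\,\E|\hat\varphi^\kappa(k)|^2-\frac{\chi}{\Lambda}\,\rho\Big(\frac k{|k|}\Big)\,\Dc(\sqrt\kappa\,k)\right|=0 .
\]
In particular, if $\chi>0$, then for each $M$ there is $C$, independent of $\kappa$, such that
\[
C^{-1}|k|^{-2}\le\E|\hat\varphi^\kappa(k)|^2\le C|k|^{-2}\qquad\text{whenever } C\le|k|\le M\kappa^{-1/2}.
\]
\end{letteredtheorem}

The cutoff $\Dc$ is given by formula \eqref{eq:D} below.

\begin{letteredtheorem}\label{thm:B}
Assume Setting \ref{set:G}.
\begin{itemize}
\item[(a)] $\E\|\Pi_{B_R}\varphi\|^2=(\chi/\Lambda+o(1))\log R$ as $R\to\infty$.
\item[(b)] $\E|\hat\varphi(k)|^2\le C|k|^{-2}$ for all $k\neq0$.
\item[(c)] If also (AP) holds, $\inf p>0$ and $\chi>0$, then $\E|\hat\varphi(k)|^2\ge c|k|^{-2}$ for all large $|k|$.
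\end{itemize}
\end{letteredtheorem}

\paragraph{(II) Sparsity.} Here we adopt the hypotheses of \cite{BC}: $\kappa=0$, $p\in L^\infty$, (ND) holds, and the zeros of $\psi$ are simple. The source is either a nonzero pure kick, or a bounded steady source whose averages in $x^1$ and in $x^2$ do not both vanish identically. Under these hypotheses, \cite[Theorem C]{BC} provides $\zeta>0$ such that, for each $q\geq1$ and all large $L$, the stationary scalar satisfies
\begin{equation}\label{eq:BC}
C^{-1}(\log_LR)^q\le\E\|\Pi_{B_R}\varphi\|^{2q}\le C(\log_LR)^q,\qquad R\ge L^\zeta,
\end{equation}
with $C$ independent of $L$. Set $\alpha=1$ if all zeros of $\psi'$ are simple, as for the sine, and $\alpha=1/2$ otherwise.

\begin{letteredtheorem}\label{thm:C}
Under these hypotheses, for each $q\ge1$ there are $C,L_0$ such that the following hold for $L\ge L_0$ and $1\le\Theta\le L$.
\begin{itemize}
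\item[(a)] For all $R\ge2$,
\[
\E\|\Pi_{\Cc_\Theta\cap B_R}(\varphi-b_0)\|^{2q}\le C(\Theta/L)^\alpha(1+\log_LR)^q .
\]
For a pure kick, $\varphi-b_0$ is the scalar just before the kick. For a steady source, the omitted term satisfies $\E\|\Pi_{\Cc_\Theta}b_0\|^{2q}\le C(\Theta/L)^{1/2}$.
\item[(b)] If $p\equiv1$, then
\[
\lim_{R\to\infty}\frac{\E\|\Pi_{\Cc_\Theta\cap B_R}\varphi\|^2}{\E\|\Pi_{B_R}\varphi\|^2}=\int_{S^1\cap\,\Cc_\Theta}\rho\ \ge\ C^{-1}(\Theta/L)^\alpha .
\]
\end{itemize}
\end{letteredtheorem}

The corresponding factor in \cite[Theorems D and F]{BC} is $(\Theta/L)^{1/8}$. By (b) and \eqref{eq:BC}, the factor $(\Theta/L)^\alpha$ is optimal when $q=1$.

\begin{remark}\
\begin{itemize}
\item[(a)] Some aperiodicity is necessary in Theorem \ref{thm:A}. If $\psi$ has period $1/d$ with $d\ge2$, Fourier mass never changes residue class modulo $d$, and the lower bound fails for the kick $f_0=\cos2\pi x^1$.
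\item[(b)] For non-uniform phases we do not identify the mode-wise prefactor, and we do not treat $\kappa>0$. Theorems \ref{thm:A} and \ref{thm:B} concern second moments at even times. For the cumulative law at large $L$, \cite{BC} also controls higher moments and intermediate times.
\end{itemize}
\end{remark}

\subsection{Discussion and Literature Review}

\paragraph{The spectrum as a renewal density.} For uniform phases the averaged spectrum obeys a closed equation. This is familiar in the physics of renewing flows \cite{HV}, and the same orthogonality drives \cite[Lemma 7]{BC}. The stationary spectrum is thus a potential for a Markov chain on $\Z^2_*$, which at high frequency resembles the wavevector dynamics of \cite{AFOG}. Since $\log|k|$ advances by $\Lambda$ per cycle, renewal theory \cite{Kes} suggests the prefactor $\chi\rho/\Lambda$. We identify weak limits by the Choquet--Deny argument used in Feller's proof of the renewal theorem \cite[Chapter XI]{Fel}.

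The main difficulty is to resolve a single lattice site. The rescaled transition probabilities oscillate and have no pointwise limit; for the sine they are squares of Bessel functions. We show that two cycles spread mass over $\approx|k|^2$ sites (Lemma \ref{lem:spread}), and that one more cycle erases lattice-scale oscillation (Lemma \ref{lem:osc}).

\paragraph{Deterministic sources.} In \cite{LM,BC}, large amplitude is used to make the correlations between successive inputs small. We remove these correlations instead, by \eqref{eq:stat}, which is Gordin's martingale decomposition \cite{Gor}. This allows a periodic source to vary on the time scale of the flow, a case left open in \cite[Section 1.3]{BC}.

\paragraph{Mixing.} Exponential mixing for the Pierrehumbert flow is due to \cite{BCG}. Decay on average in $H^{-s}$ was developed in \cite{BFPS}; see also \cite{DD}, and \cite{ACF} for its stability under diffusion. We prove the version we need by a similar quasi-compactness argument. The use of shears to exclude invariant structures in Lemma \ref{lem:expand} is close to \cite{Pot}.

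\subsection*{Plan for the paper}
Section \ref{sec:mix} studies the Fourier chain and proves Propositions \ref{prop:stat} and \ref{prop:flux}. Section \ref{sec:batch} proves Theorems \ref{thm:A} and \ref{thm:B}, and Section \ref{sec:sparse} proves Theorem \ref{thm:C}.

\section{Negative Regularity Mixing}\label{sec:mix}

\paragraph{Notation.} Until Section \ref{sec:sparse}, constants may depend on $\psi,L,p$ and the source, but not on $\kappa$ or the phases. A kernel acts by $Km(k)=\sum_\ell K(k,\ell)m(\ell)$, and $K(k,E)=\sum_{\ell\in E}K(k,\ell)$.

\subsection{Preliminaries: the Fourier chain}

Let $U=\exp(\kappa\Delta-L\psi(x^1)\partial_2)$ and $\tau_\omega g(x)=g(x^1+\omega,x^2)$. The vertical step with phase $\omega$ is $\tau_\omega U\tau_{-\omega}$. It preserves $k_2$, and its $(k,\ell)$ matrix entry is $e^{2\pi i(k_1-\ell_1)\omega}\langle Ue_\ell,e_k\rangle$. Set
\[
K^\rv(k,\ell)=|\langle Ue_\ell,e_k\rangle|^2,\qquad K=K^\rh K^\rv,\qquad P=K^\top,
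\]
where $K^\rh$ is $K^\rv$ with the coordinates exchanged. All row and column sums are at most $1$, with equality if $\kappa=0$. Transposing a one-shear kernel replaces $L$ by $-L$. Parseval's identity in each phase gives
\begin{equation}\label{eq:closure}
(\inf p)^2\,K|\hat g|^2\ \le\ \E|\widehat{\Sc g}|^2\ \le\ \|p\|_\infty^2\,K|\hat g|^2 ,
\end{equation}
with equalities when $p\equiv1$.

By energy estimates and duality, $U$ and $U^*$ are bounded on $H^r$ for $|r|\le2$, uniformly in $\kappa$. Duhamel's formula then gives $\|(U_\kappa-U_{\kappa'})g\|\le C|\kappa-\kappa'|\,\|g\|_{H^2}$. Consequently
\begin{equation}\label{eq:mom}
\sum_\ell K(k,\ell)|\ell|^r\le C|k|^r\quad(|r|\le4),\qquad
\sum_\ell|K_\kappa-K_{\kappa'}|(k,\ell)\le C|\kappa-\kappa'|\,|k|^2 .
\end{equation}
The same bounds hold for $P$ and for the one-shear kernels.

\begin{lemma}\label{lem:wkb}
Let $\beta_k(y)=\exp\big(-4\pi^2\kappa\int_0^1|(k_1+tLk_2\psi'(y),k_2)|^2\dif t\big)$. Then $\|\beta_k\|_{C^1}\le C$ and
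\[
\big\|U^*e_k-e_k\,e^{2\pi iLk_2\psi(x^1)}\beta_k(x^1)\big\|\le C/|k| .
\]
There is no error when $\kappa=0$.
\end{lemma}
\begin{proof}
Put $\Phi=k\cdot x+tLk_2\psi(x^1)$ and $\beta=\exp(-4\pi^2\kappa\int_0^t|\nabla\Phi|^2)$. For $t\le1$ we have $|\nabla\Phi|\asymp|k|$. Hence $\beta$, $\partial_1\beta$ and $\partial_1^2\beta$ are all $O(e^{-c\kappa|k|^2t})$. The function $e^{2\pi i\Phi}\beta$ solves $\partial_tw=L\psi\partial_2w+\kappa\Delta w$ up to a residual of modulus
\[
\kappa\,\big|4\pi i\,\partial_1\Phi\,\partial_1\beta+2\pi i\,\partial_1^2\Phi\,\beta+\partial_1^2\beta\big|\le C\kappa|k|e^{-c\kappa|k|^2t}.
\]
Integrate in time, using that the semigroup contracts $L^2$.
\end{proof}

We use van der Corput's lemma \cite[Chapter VIII]{Ste} in the following form. On an interval of length at most $1$, $|\int e^{i\Phi}\beta|\le C\lambda^{-1/2}\|\beta\|_{C^1}$ if $|\Phi''|\ge\lambda$, and $|\int e^{i\Phi}\beta|\le C\lambda^{-1}\|\beta\|_{C^1}$ if $\Phi'$ is monotone and $|\Phi'|\ge\lambda$. The next lemma sharpens the cutoff argument of \cite[Lemma 7]{BC}.

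\begin{lemma}\label{lem:anti}
If $k_2\ne0$ and $J\subset\Z$, then $K^\rv(k,J\times\{k_2\})\le C\big(|J|/(L|k_2|)\big)^{1/2}$. When $\kappa=0$, the constant depends only on $\psi$.
\end{lemma}
\begin{proof}
Split $e^{2\pi iLk_2\psi}\beta_k$ into its restriction to the $\varepsilon$-neighborhood of $\{\psi''=0\}$ and the rest. The first piece has squared $L^2$ norm at most $C\varepsilon$. The second lives on boundedly many intervals where $|\psi''|\ge c\varepsilon$, so its Fourier coefficients are $O((\varepsilon L|k_2|)^{-1/2})$. By Lemma \ref{lem:wkb}, the quantity in question is at most
\[
C\Big(\varepsilon+\frac{|J|}{\varepsilon L|k_2|}+|k|^{-2}\Big),
\]
and the last term is absent if $\kappa=0$. Take $\varepsilon=(|J|/(L|k_2|))^{1/2}$.
\end{proof}

A \emph{scaling sequence} is a sequence $R\to\infty$, together with diffusivities $\kappa=\kappa_R$ and modes $k_R$, such that
\[
\kappa R^2\to\varkappa\in[0,\infty],\qquad k_R/R\to\xi\in\R^2_* .
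\]
For a function $G$ on $\R^2_*$ write $G_R(k)=G(k/R)$, and define
\[
Q^\rv_\varkappa G(\xi)=\E\Big[\exp\Big(-8\pi^2\varkappa\int_0^1|(\xi_1+ta\xi_2,\xi_2)|^2\dif t\Big)\,G(\xi_1+a\xi_2,\xi_2)\Big].
\]
Define $Q^\rh_\varkappa$ by exchanging coordinates, and put $Q_\varkappa=Q^\rh_\varkappa Q^\rv_\varkappa$; thus $Q_\infty=0$. We abbreviate $Q=Q_0$. Then $QG(\xi)=\E G(A^{-1}\xi)$, and the adjoint of $Q$ for Lebesgue measure is $Q^*G(\xi)=\E G(A\xi)$. On nonnegative functions, $Q_\varkappa\le Q$ and $Q_\varkappa^*\le Q^*$.

\begin{lemma}\label{lem:weak}
Let $G\in C(\R^2_*)$ satisfy $|G|\le C(1+|\xi|^{-2})$. Along a scaling sequence,
\[
K^nG_R(k_R)\to Q_\varkappa^nG(\xi),\qquad P^nG_R(k_R)\to(Q^*_\varkappa)^nG(\xi).
\]
The analogous statement holds for any finite product of one-shear kernels.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:wkb}, for $t\in\R$,
\begin{align*}
\sum_\ell K^\rv(k_R,\ell)e^{2\pi it\ell_1/R}&=\langle\tau_{t/R}U^*e_{k_R},U^*e_{k_R}\rangle\\
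&=\int_\T e^{2\pi it(\xi_1+L\psi'(y)\xi_2)}\beta_{k_R}(y)^2\dif y+o(1).
\end{align*}
L\'evy's continuity theorem gives the claim for one shear and bounded $G$. It holds for every choice of $k_R$, so it can be iterated. The case $r=-4$ of \eqref{eq:mom} supplies the uniform integrability needed for unbounded $G$.
\end{proof}

\begin{lemma}\label{lem:spread}
For each $\varepsilon>0$ there are $\varepsilon',R_0>0$, independent of $\kappa$, such that $K^2(k,E)\le\varepsilon$ whenever $|k|\ge R_0$ and $|E|\le\varepsilon'|k|^2$.
\end{lemma}
\begin{proof}
It suffices to show that $K^2(k_R,E_R)\to0$ along a scaling sequence when $|E_R|=\varepsilon_R^2R^2$ and $\varepsilon_R\to0$. The row $K^2(k_R,\cdot)$ is the law of a killed chain that resamples the second, first, second and first coordinates in turn. Call the new values $n_1,\dots,n_4$, so that the chain ends at $(n_4,n_3)$.

The law of $a$ has no atoms, so in the limiting chain each resampled coordinate is almost surely nonzero. By Lemma \ref{lem:weak}, the probability of surviving with $\min(|n_2|,|n_3|)<\delta R$ therefore tends to zero as $R\to\infty$ and then $\delta\to0$.

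At most $\varepsilon_RR$ horizontal lines contain more than $\varepsilon_RR$ points of $E_R$. Apply Lemma \ref{lem:anti} to the event that $n_3$ selects such a line, and then to $n_4$ on the other lines. The probability of ending in $E_R$ with $|n_2|,|n_3|\ge\delta R$ is at most $C(\varepsilon_R/\delta)^{1/2}\to0$.
\end{proof}

\subsection{The limiting matrix product}

By (ND), the law of $a$ is absolutely continuous. Its support is the interval $L\psi'(\T)$, which has $0$ in its interior. The support of $A$ therefore contains the identity and all small upper and lower unipotent matrices. So the supports of $n$-fold products of copies of $A$, or of $A^{-1}$, increase to $SL_2(\R)$.

Furstenberg's theorem \cite[Part A, Chapters II--III]{BL} now gives three facts. There is a unique stationary law $\nu$ on the projective line. We have $\Lambda=\int\E\log|A\theta|\dif\nu(\theta)>0$. Finally, $n^{-1}\E\log|A_n\cdots A_1\theta|\to\Lambda$ uniformly in $\theta\in S^1$. The same facts hold for $A^{-1}$.

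Choose $N$ so that the expected logarithmic growth over $N$ steps is at least $1$ for every $\theta$. Since the matrices are bounded, a Taylor expansion in $s$ followed by iteration gives, for small $s\in(0,1/2]$,
\begin{equation}\label{eq:V}
Q^nV+(Q^*)^nV\le Ce^{-cn}V,\qquad V(\xi):=|\xi|^{-2s}.
\end{equation}

\begin{lemma}\label{lem:matrix}\
\begin{itemize}
\item[(a)] $Q^2$ maps bounded subsets of $L^\infty_{\rm loc}(\R^2_*)$ to locally equicontinuous families.
\item[(b)] If $w\ge0$ is continuous and $Q^nw(\xi)=0$ for one $\xi$ and all large $n$, then $w\equiv0$.
\item[(c)] The density $\rho$ exists and is continuous and positive. The function $H(\xi):=\rho(\xi/|\xi|)|\xi|^{-2}$ satisfies $QH=H$.
\item[(d)] If $|w|\le C|\xi|^{-2}$ and $Qw=w$ a.e., then $w$ is a multiple of $H$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The product of four alternating unipotents is a polynomial map $\R^4\to SL_2(\R)$. It is a submersion somewhere, and hence almost everywhere. So $Q^2w(\xi)=\int w(g\xi)\lambda(g)\dif g$ for a compactly supported $\lambda\in L^1(SL_2(\R))$. Now use the continuity of translation in $L^1$.

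(b) The function $w$ vanishes on $SL_2(\R)\xi=\R^2_*$.

(c) For $g\in SL_2(\R)$, the map $\theta\mapsto g\theta/|g\theta|$ has Jacobian $|g\theta|^{-2}$. On continuous even functions homogeneous of degree $-2$, the operator $Q$ therefore acts as the projective chain acts on densities. In particular it preserves the integral over $S^1$. On this space $Q^2$ is positive and, by (a), compact. The Krein--Rutman theorem gives a nonnegative eigenfunction $w$ of $Q^2$, and integration shows that its eigenvalue is $1$. Then $w+Qw$ is fixed by $Q$, and it is positive by (b). Normalizing it gives $H$.

(d) By (a) we may take $h=w/H$ continuous. Fix $t>0$ and let $M=\sup_\xi[h(t\xi)-h(\xi)]$. Choose a maximizing sequence $r_j\theta_j$ with $\theta_j\to\theta\in S^1$. Since $Q$ commutes with dilations, (a) lets us assume that $h(r_j\,\cdot)\to h_\infty$ locally uniformly. The function $(M-h_\infty(t\,\cdot)+h_\infty)H$ is nonnegative, is fixed by $Q$, and vanishes at $\theta$. By (b), $h_\infty(t\xi)=h_\infty(\xi)+M$ for all $\xi$. As $h_\infty$ is bounded, $M=0$.

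This holds for every $t$, so $h$ is dilation invariant and attains its maximum. Apply (b) to $(\max h-h)H$.
\end{proof}

\subsection{Decay on average}

The next two lemmas concern $\kappa=0$ and any $p\in L^\infty$. Two cycles that differ only in the first phase differ by a vertical shear with profile $d=L(\psi(\cdot+\omega')-\psi(\cdot+\omega))$. Two that differ only in the second phase differ by a horizontal shear of the same form. We call these \emph{difference shears}. The level sets of $\psi'$ are finite, so by Fubini's theorem $d'\ne0$ a.e., for a.e.\ pair $(\omega,\omega')$.

\begin{lemma}\label{lem:qual}
We have $\|\E\Sc\|_{L^2\to L^2}<1$. For every $k\neq0$ and $s>0$, $\E\|\Sc_{0,n}e_k\|_{H^{-s}}^2\to0$.
\end{lemma}
\begin{proof}
The averaged vertical step multiplies the $j$th Fourier coefficient in $x^2$ by
\[
\int_\T p(\omega-x^1)e^{-2\pi ijL\psi(\omega)}\dif\omega .
\]
This is continuous in $x^1$ and has modulus less than $1$ for $j\ne0$. It tends to zero uniformly as $|j|\to\infty$, by the Riemann--Lebesgue lemma and the compactness in $L^1$ of the translates of $p$. So the averaged vertical step fixes functions of $x^1$, and acts on their orthogonal complement with norm at most some $\gamma<1$. The horizontal step does the same with $x^2$. Mean-zero functions of $x^1$ and of $x^2$ are orthogonal, so the composition has norm at most $\gamma$.

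Next, $\mathcal P\Gamma=\E\,\Sc\Gamma\Sc^*$ is a contraction on Hilbert--Schmidt operators. By Foguel's theorem \cite{Fog}, $\mathcal P^n\to0$ weakly unless some $\Gamma\ne0$ satisfies $\|\mathcal P\Gamma\|=\|\mathcal P^*\Gamma\|=\|\Gamma\|$. For such a $\Gamma$, strict convexity makes $\Sc\Gamma\Sc^*$ and $\Sc^*\Gamma\Sc$ almost surely constant. Hence $\Gamma$ commutes with almost all difference shears of both kinds.

The eigenspaces of $\Gamma\Gamma^*$ with nonzero eigenvalue are finite-dimensional and invariant under these shears. But every eigenfunction of a vertical difference shear is a function of $x^1$, and every eigenfunction of a horizontal one is a function of $x^2$. So $\Gamma=0$. We conclude that $\E|\langle\Sc_{0,n}e_k,e_\ell\rangle|^2\to0$ for all $\ell$. This suffices because $\|\Sc_{0,n}e_k\|=1$.
\end{proof}

\begin{lemma}\label{lem:expand}
Let $\Phi^n$ be the Lagrangian flow over $n$ cycles, and let $\xi_n=D\Phi^n(x)^{-\top}\xi$. Then $\Lambda>0$, and $n^{-1}\E\log|\xi_n|\to\Lambda$ uniformly in $(x,\xi)\in\T^2\times S^1$.
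\end{lemma}
\begin{proof}
The one-point chain has an absolutely continuous kernel. By Lemma \ref{lem:qual}, Lebesgue measure is thus its only stationary law. By the Krylov--Bogolyubov argument, it is enough to show that $\Lambda>0$ and that every ergodic stationary law of the projective chain has growth rate $\Lambda$. By Oseledets' theorem that rate is $\pm\Lambda$.

If $\Lambda=0$, Furstenberg's criterion \cite{Led} gives a measurable family of probabilities $\nu_x$ on the projective line that is equivariant under almost every cycle. If $\Lambda>0$ and the rate is $-\Lambda$, then the stable Oseledets line is non-random, and it provides such a family.

In either case $\dif x\,\nu_x$ is invariant under almost every cycle, and hence under almost all difference shears. A vertical one fixes $x^1$ and sends $\xi$ to $(\xi_1-d'(x^1)\xi_2,\xi_2)$. Poincar\'e recurrence forces $\xi_2=0$ almost everywhere. A horizontal one forces $\xi_1=0$, a contradiction.
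\end{proof}

\begin{proposition}\label{prop:decay}
In either setting there is $s\in(0,1/2]$ such that, for all $n\ge0$ and $R\ge1$,
\[
\E\|\Sc_{0,n}g\|^2_{H^{-s}}\le Ce^{-cn}\|g\|_{H^{-s}}^2,\qquad
\sum_{n\ge0}\E\|\Pi_{B_{2R}\setminus B_R}\Sc_{0,n}g\|^2\le C\|g\|^2 .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: high frequencies.} We claim that there are $s$, $N$, $\gamma<1$ and a finite set $F$, all independent of $\kappa$, such that
\begin{equation}\label{eq:high}
\E\|\Sc_{0,N}g\|_{H^{-s}}^2\le\gamma^2\|g\|_{H^{-s}}^2\qquad\text{whenever }\Pi_Fg=0.
\end{equation}
In Setting \ref{set:U}, the left side equals $\sum_\ell|\hat g(\ell)|^2P^NV(\ell)$. Use \eqref{eq:V} to choose $N$ with $(Q^*)^NV\le V/4$. By Lemma \ref{lem:weak}, $P^NV\le V/2$ outside a finite set, uniformly in $\kappa$.

In Setting \ref{set:G}, let $|D|$ be the multiplier $|k|$ and let $X=\log|D|$. The operator $\mathcal G_z=|D|^{-z}\Sc_{0,N}|D|^z$ is bounded and analytic in $|\operatorname{Re}z|<1$. In operator norm, therefore,
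\begin{equation}\label{eq:Z}
\E\,\mathcal G_s^*\mathcal G_s=I-2sZ_N+O_N(s^2),\qquad Z_N:=\E\,\Sc_{0,N}^*X\Sc_{0,N}-X .
\end{equation}
By the change of variables formula for pseudodifferential operators, $Z_N$ is, up to a compact operator, of order zero with principal symbol $\E\log(|\xi_N|/|\xi|)$. Its essential spectrum is the range of this symbol. So by Lemma \ref{lem:expand}, for each $\varepsilon>0$ there are $N$, $C$ and a finite set $F$ with
\begin{equation}\label{eq:Z2}
\big|\langle Z_Ng,g\rangle-N\Lambda\|g\|^2\big|\le N\varepsilon\|g\|^2+C\|\Pi_Fg\|^2 .
\end{equation}
Taking $\varepsilon=\Lambda/2$ and then $s$ small gives \eqref{eq:high}.

\emph{Step 2: decay.} Let $c_j$ be the norm of $\Sc_{0,jN}:H^{-s}\to L^2(\P;H^{-s})$, and let $d_j$ be the norm of its restriction to the modes in $F$. By \eqref{eq:high} and independence, $c_j\le d_j+\gamma c_{j-1}$. Hence
\[
c_j\le\gamma^j+\sum_{i=1}^j\gamma^{j-i}d_i .
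\]
Each $d_i$ is continuous in $\kappa$. For fixed $\kappa$ we have $d_i\to0$, by Lemma \ref{lem:qual} if $\kappa=0$ and by Poincar\'e's inequality otherwise. So every admissible $\kappa$ has a neighborhood on which $c_j\le1/2$ for some $j$. Compactness and submultiplicativity give the first estimate.

\emph{Step 3: shells.} In Setting \ref{set:U}, we must bound the expected number of visits of the chain $P$ to the shell $B_{2R}\setminus B_R$. By the strong Markov property we may start at a point $\ell$ of the shell. The expected number is then at most $(2R)^{2s}\sum_nP^nV(\ell)\le C$, by Step 2.

In Setting \ref{set:G} we use almost orthogonality. Write $\Pi$ for the shell projection, and put
\[
g_n=\Pi\Sc_{0,n}g,\qquad y_n^2=\E\|g_n\|^2,\qquad G=\sum_{n\le M}\Sc_{0,n}^*g_n .
\]
For $i\le j$, unitarity, independence and Step 2 give
\[
\big|\E\langle\Sc_{0,i}^*g_i,\Sc_{0,j}^*g_j\rangle\big|=\big|\E\langle\Pi\Sc_{i,j}g_i,g_j\rangle\big|\le Ce^{-c(j-i)}y_iy_j .
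\]
Thus $\E\|G\|^2\le C\sum_{n\le M}y_n^2=C\,\E\langle G,g\rangle\le C\|g\|(\E\|G\|^2)^{1/2}$. It follows that $\sum_{n\le M}y_n^2\le C\|g\|^2$ for every $M$.
\end{proof}

\subsection{Stationary states}

\begin{proof}[Proof of Proposition \ref{prop:stat}]
In Setting \ref{set:G}, $I-\E\Sc$ is invertible on $L^2$ by Lemma \ref{lem:qual}. In Setting \ref{set:U}, $\E\Sc$ commutes with translations, so it is a Fourier multiplier $\sigma_\kappa(k)$. Proposition \ref{prop:decay} applied to $e_k$ gives $|\sigma_\kappa(k)|^{2n}\le Ce^{-cn}$ for all $n$, whence $\sup_{k,\kappa}|\sigma_\kappa(k)|<1$. In both settings $\bar\varphi=(I-\E\Sc)^{-1}\E b$. In Setting \ref{set:U}, dominated convergence shows that $\bar\varphi$ and $\eta$ depend continuously on $\kappa$ in mean square.

Each $\eta_n$ has mean zero and is independent of later phases. So the terms of the series in \eqref{eq:stat} are orthogonal, mode by mode. The series converges in $L^2(\P;H^{-s})$ by Proposition \ref{prop:decay}, and substitution shows that its law is stationary. Two solutions with the same phases differ by $\Sc_{0,n}$ applied to their initial difference. This gives attraction and uniqueness.
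\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Suppose that $\eta=0$ almost surely. Then the solution started from $\bar\varphi$ returns to $\bar\varphi$ after one cycle. Its value $g$ at time $1$ is a function of $\omega^1$. Solving backward shows that it is also a function of $\omega^2$, so it is deterministic.

Take the $j$th Fourier coefficient in $x^2$, with $j\ne0$. For a.e.\ $y$ and almost every $\omega^1$,
\[
g_j(y)=e^{-iz}\bar\varphi_j(y)+\int_0^1e^{-iz(1-t)}f_j(t,y)\dif t,\qquad z=2\pi jL\psi(y+\omega^1).
\]
For fixed $y$ these $z$ fill a set of positive measure, so by analyticity the identity holds for all $z$. Uniqueness of Fourier transforms of measures gives $g_j=\bar\varphi_j=f_j=0$. Thus $g$, $\bar\varphi$ and $f(t,\cdot)$, $t\in(0,1)$, depend only on $x^1$. Likewise $g$ and $f(t,\cdot)$, $t\in(1,2)$, depend only on $x^2$. Hence $g=0$, and
\[
-\int_0^1f\dif t=\bar\varphi=f_0+\int_1^2f\dif t.
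\]
Conversely, under the stated conditions $-\int_0^1f\dif t$ is fixed by every cycle, so $\eta=0$.
\end{proof}

\section{Batchelor's Law}\label{sec:batch}

\paragraph{Notation.} Put $\tilde\varphi=\varphi-\bar\varphi$, and let $m(k)$ and $\tilde m(k)$ be the second moments of the $k$th Fourier coefficients of $\varphi$ and $\tilde\varphi$. Then $m=|\hat{\bar\varphi}|^2+\tilde m$. For functions $h$ on $\Z^2_*$ set
\[
\|h\|_*=\sup_k|k|^2|h(k)|,\qquad\|h\|_{\rm sh}=\sup_{R\ge1}\sum_{R\le|k|<2R}|h(k)| .
\]

\subsection{The mode-wise upper bound}

The following inequality is of Doeblin--Fortet type.

\begin{lemma}\label{lem:DF}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that $\|K^2h\|_*\le\varepsilon\|h\|_*+C_\varepsilon\|h\|_{\rm sh}$ for all $h\geq0$.
\end{lemma}
\begin{proof}
Fix $k$, and let $R=|k|$ and $\mathcal A=\{\delta R\le|\ell|\le R/\delta\}$. We have
\begin{equation}\label{eq:tails}
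R^2/|\ell|^2\le\delta^2(1+R^4/|\ell|^4)\qquad\text{for }\ell\notin\mathcal A .
\end{equation}
By \eqref{eq:mom}, these modes contribute at most $C\delta^2\|h\|_*$ to $R^2K^2h(k)$. The set
\[
E=\{\ell\in\mathcal A:R^2h(\ell)>T\|h\|_{\rm sh}\}
\]
has at most $C_\delta R^2/T$ elements, and $\mathcal A$ contributes at most $T\|h\|_{\rm sh}+\delta^{-2}K^2(k,E)\|h\|_*$.

Choose $\delta$ small, and then $T$ and $R_0$ large according to Lemma \ref{lem:spread}. This settles $R\ge R_0$. For $R<R_0$ use $K^2h\le\sup h\le\|h\|_{\rm sh}$.
\end{proof}

\begin{proposition}\label{prop:upper}
In either setting $\|m\|_*\le C$. For each fixed $n$, as $|k|\to\infty$ and uniformly in $\kappa$,
\begin{equation}\label{eq:iter}
m=K^nm+o(|k|^{-2})\ \text{ in Setting \ref{set:U}},\qquad
(\inf p)^{2n}K^nm\le2m+o(|k|^{-2})\ \text{ in Setting \ref{set:G}}.
\end{equation}
\end{proposition}
\begin{proof}
Let $m_j$ be the averaged spectrum of the solution started from zero. That solution is
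\[
\varphi_j=\bar\varphi-\Sc_{0,j}\bar\varphi+\sum_{i=1}^j\Sc_{i,j}\eta_i .
\]
Orthogonality and Proposition \ref{prop:decay} give $\|m_j\|_{\rm sh}\le C$. Also $\varphi_j-\Sc_{j-2,j}\varphi_{j-2}$ is bounded in $H^1$, so \eqref{eq:closure} gives
\[
m_j\le2\|p\|_\infty^4K^2m_{j-2}+C|k|^{-2}.
\]
By Lemma \ref{lem:DF}, $\|m_j\|_*\le\frac12\|m_{j-2}\|_*+C$. Since $m_0=0$ and $m_{2j}\to m$ pointwise, we obtain $\|m\|_*\le C$.

Over $n$ cycles, the stationary scalar is $\Sc_{-n,0}$ applied to an independent copy of itself, plus the accumulated input. The Fourier coefficients of that input are $o(|k|^{-1})$, uniformly in $\kappa$ and the phases. To see this, approximate $f$ and $f_0$ by $H^2$-valued data and use the $H^1$ and $H^2$ bounds on the propagators. Now \eqref{eq:iter} follows from \eqref{eq:closure}.
\end{proof}

\subsection{Weak limits}

In this subsection and the next, $R\to\infty$ along a sequence with $\kappa R^2\to0$. For functions $h^R$ with $\|h^R\|_*\le C$, write $h^R\rightharpoonup w$ if
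\[
\sum_kh^R(k)G(k/R)\to\int wG\qquad\text{for all }G\in C_c(\R^2_*).
\]
Such limits exist along subsequences, and they satisfy $|w|\le C|\xi|^{-2}$. By dominated convergence, we may replace $G(k/R)$ by any test functions that are $O(\min(|k|/R,R/|k|))$ and converge locally uniformly after rescaling.

By \eqref{eq:mom} and Lemma \ref{lem:weak}, $PG_R$ is such a family, with limit $Q^*G$. Hence
\begin{equation}\label{eq:Kweak}
h^R\rightharpoonup w\quad\Longrightarrow\quad Kh^R\rightharpoonup Qw .
\end{equation}

\begin{proposition}\label{prop:weaklaw}
In Setting \ref{set:U}, $m\rightharpoonup(\chi/\Lambda)H$.
\end{proposition}
\begin{proof}
Let $w$ be a subsequential limit. By \eqref{eq:iter} and \eqref{eq:Kweak}, $Qw=w$. So $w=c_0H$ for some $c_0$, by Lemma \ref{lem:matrix}(d). Since $\bar\varphi$ converges in $L^2$ as $\kappa\to0$, also $\tilde m\rightharpoonup w$.

It remains to find $c_0$. Let $0\le G\le1$ be continuous and radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. By \eqref{eq:stat} and \eqref{eq:closure}, $\tilde m=K\tilde m+\E|\hat\eta|^2$. Therefore
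\[
\sum_k\tilde m(k)\,(G_R-PG_R)(k)=\sum_k\E|\hat\eta(k)|^2G_R(k)\longrightarrow\chi .
\]
By \eqref{eq:mom}, $|G_R-PG_R|$ is at most $C(\kappa+R^{-2})|k|^2$ for $|k|\le R$, and at most $CR^2/|k|^2$ for $|k|\ge R$. We may thus pass to the limit on the left. Frullani's integral gives
\begin{align*}
\chi=c_0\int H\,(G-Q^*G)&=c_0\int_{S^1}\rho(\theta)\,\E\int_0^\infty\big(G(r\theta)-G(rA\theta)\big)\frac{\dif r}r\dif\theta\\
&=c_0\int_{S^1}\rho(\theta)\,\E\log|A\theta|\dif\theta=c_0\Lambda .\qedhere
\end{align*}
\end{proof}

\subsection{From weak limits to single modes}

\begin{lemma}\label{lem:osc}
Assume (AP) and $\kappa=0$. Let $v=v^R$ satisfy $|v|\le1$ and be supported in $B_{CR}$. Suppose that $R^{-2}\sum_kv(k)G(k/R)\to0$ for every $G\in C(\R^2)$. Then $\|Kv\|_{\ell^2}=o(R)$.
\end{lemma}
\begin{proof}
Put
\[
I_n(\theta)=\int_\T e^{-2\pi inL(\psi(y+\theta)-\psi(y))}\dif y,\qquad\gamma(T)=\sup\{|I_n(\theta)|:|\theta|\le\tfrac12,\ |n\theta|\ge T\}.
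\]
We first show that $\gamma(T)\to0$ as $T\to\infty$. Suppose that $|n_j\theta_j|\to\infty$ and $\theta_j\to\theta$. The functions $(\psi(\cdot+\theta_j)-\psi)/\theta_j$ converge in $C^2$. The critical set of the limit is closed and null, by (AP) if $\theta\ne0$ and by (ND) if $\theta=0$. Integration by parts outside a small neighborhood of this set gives $I_{n_j}(\theta_j)\to0$.

The kernel $K^\rv$ is a convolution in $k_1$. Taking Fourier series in $k_1$, with dual variable $r^1$, turns it into multiplication by $I_{k_2}(r^1)$. Equivalently, writing $\check v(r)=\sum_kv(k)e_k(r)$ for $r\in[-\frac12,\frac12)^2$,
\begin{equation}\label{eq:twopoint}
(K^\rv v)^\vee(r)=\int_\T\check v\big(r^1,\ r^2-L(\psi(y+r^1)-\psi(y))\big)\dif y .
\end{equation}
Let $\Pi^i$ be the projection that multiplies $\check v$ by the indicator of $\{|r^i|\le T/R\}$. Decompose
\[
Kv=K^\rh(1-\Pi^2)K^\rv v+K^\rh\Pi^2K^\rv(1-\Pi^1)v+K^\rh\Pi^2K^\rv\Pi^1v .
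\]
Both kernels are contractions on $\ell^2$ and on $\ell^\infty$, and $\|v\|_{\ell^2}\le CR$.

In the second term, split $v$ according to whether $|k_2|<\delta R$. The part in this strip has norm at most $C\delta^{1/2}R$. On the other part, $K^\rv(1-\Pi^1)$ has norm at most $\gamma(\delta T)$. The first term is treated in the same way with the coordinates exchanged, since $K^\rv v$ is bounded by $1$ and supported in $|k_2|\le CR$. Together these two terms have norm at most $C(\delta^{1/2}+\gamma(\delta T))R$.

By \eqref{eq:twopoint}, the squared norm of the third term is at most
\[
\int_{|r|\le CT/R}|\check v(r)|^2\dif r=R^2\int_{|r|\le CT}\big|R^{-2}\check v(r/R)\big|^2\dif r=o(R^2),
\]
because the last integrand is bounded and tends to zero pointwise. Let $R\to\infty$, then $T\to\infty$, then $\delta\to0$.
\end{proof}

\begin{proposition}\label{prop:local}
Assume (AP). If $h^R\rightharpoonup w$ and $k_R/R\to\xi\ne0$, then for every $n\ge5$,
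\[
R^2K^nh^R(k_R)\to Q^nw(\xi).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:Kweak} it suffices to take $n=5$. The function $W=Q^2w$ is continuous by Lemma \ref{lem:matrix}(a). Put $v=R^2K^2h^R-W_R$. Then $|v(k)|\le CR^2/|k|^2$, and $R^{-2}v\rightharpoonup0$ by \eqref{eq:Kweak}. Lemma \ref{lem:weak} gives $K^3W_R(k_R)\to Q^5w(\xi)$, so we must show that $K^3v(k_R)\to0$.

Let $v'$ be the restriction of $v$ to $\{\delta R\le|k|\le R/\delta\}$. By \eqref{eq:tails} and \eqref{eq:mom},
\[
|K^3(v-v')(k_R)|\le C\delta^2,\qquad|K^2(K-K_0)v'(k_R)|\le C_\delta\,\kappa R^2\to0,
\]
where $K_0$ is the kernel for $\kappa=0$. The function $K_0v'$ is bounded by $C_\delta$. By Lemma \ref{lem:osc}, for each $\varepsilon>0$ it exceeds $\varepsilon$ in modulus at only $o(R^2)$ sites. Lemma \ref{lem:spread} then gives $K^2K_0v'(k_R)\to0$. Let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

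\paragraph{The dissipative cutoff.} Since $Q_1H\le QH=H$, the sequence $Q_1^nH$ decreases, and we may define
\begin{equation}\label{eq:D}
\Dc=\frac1H\lim_{n\to\infty}Q_1^nH\quad\text{on }\R^2_*,\qquad\Dc(0)=1 .
\end{equation}
The damping factor in $Q_1$ lies between $e^{-C|\xi|^2}$ and $e^{-c|\xi|^2}$. This gives $\Dc\le e^{-c|\xi|^2}$, and also
\[
0\le H-Q_1H\le C\min(1,|\xi|^{-2})\le CV.
\]
By \eqref{eq:V}, $0\le Q_1^nH-Q_1^{n+1}H\le Ce^{-cn}V$. So the convergence in \eqref{eq:D} is locally uniform, and $1-\Dc\le C|\xi|^{2-2s}$. Hence $\Dc$ is continuous on $\R^2$.

If $\Dc(\xi)=0$, then $Q_1^n(H\Dc)(\xi)=0$ for all $n$. The damping is positive, so $Q^n(H\Dc)(\xi)=0$ too. Lemma \ref{lem:matrix}(b) would then give $\Dc\equiv0$ on $\R^2_*$, which is false. So $\Dc>0$. By scaling, $Q_\varkappa^nH(\xi)\to H(\xi)\Dc(\sqrt\varkappa\,\xi)$ for finite $\varkappa$.

\paragraph{Reduction.} Put $c_0=\chi/\Lambda$. By compactness, it suffices to prove that
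\[
R^2m(k_R)\to c_0H(\xi)\Dc(\sqrt\varkappa\,\xi)
\]
along every scaling sequence with $R=|k_R|$. The right side is read as $0$ when $\varkappa=\infty$.

\paragraph{Case $\varkappa=0$.} Combine \eqref{eq:iter} for $n=5$ with Propositions \ref{prop:weaklaw} and \ref{prop:local}.

\paragraph{Case $\varkappa=\infty$.} By Proposition \ref{prop:upper}, $R^2m(k_R)\le CKH_R(k_R)+o(1)$. This tends to zero by Lemma \ref{lem:weak}.

\paragraph{Case $0<\varkappa<\infty$.} Let $\varepsilon>0$. By the first case, there is $\delta>0$ such that $|m-c_0H|\le\varepsilon H$ whenever $|k|\ge1/\delta$ and $\kappa|k|^2\le\delta$. At all other modes we use $\|m\|_*\le C$. Thus, on all of $\Z^2_*$,
\[
|m-c_0H|\le\varepsilon H+C_\varepsilon|k|^{-4}+C_\varepsilon\kappa^{1-s}|k|^{-2s}.
\]
Apply $R^2K^n$ and evaluate at $k_R$. By \eqref{eq:iter}, \eqref{eq:mom}, Lemma \ref{lem:weak} and \eqref{eq:V},
\[
\limsup_{R\to\infty}\big|R^2m(k_R)-c_0Q_\varkappa^nH(\xi)\big|\le\varepsilon H(\xi)+C_\varepsilon\varkappa^{1-s}e^{-cn}.
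\]
Let $n\to\infty$ and then $\varepsilon\to0$. The two-sided bound in the theorem follows because $\rho$ and $\Dc$ are continuous and positive. \qed

\subsection{Proof of Theorem \ref{thm:B}}

Part (b) is contained in Proposition \ref{prop:upper}.

\paragraph{Part (a).} By (b), $Y_s:=\E\|\tilde\varphi\|^2_{H^{-s}}$ is finite for all $s>0$. Fix $\varepsilon>0$ and take $N$ as in \eqref{eq:Z2}. Let $\tilde\varphi'$ be a copy of $\tilde\varphi$ independent of $\Sc_{0,N}$. Stationarity and orthogonality give, as $s\to0$,
\[
Y_s-\E\|\Sc_{0,N}\tilde\varphi'\|_{H^{-s}}^2=\sum_{i=1}^N\E\|\Sc_{i,N}\eta_i\|_{H^{-s}}^2\longrightarrow N\chi .
\]
Apply \eqref{eq:Z} and \eqref{eq:Z2} to $|D|^{-s}\tilde\varphi'$. They show that the left side equals
\[
2sNY_s\big(\Lambda+O(\varepsilon)+O_N(s)\big)+O_N(s).
\]
As $\varepsilon$ is arbitrary, $2s\sum_k|k|^{-2s}\tilde m(k)\to\chi/\Lambda$. Karamata's Tauberian theorem, in the variable $\log|k|$, gives $\sum_{|k|<R}\tilde m(k)=(\chi/\Lambda+o(1))\log R$. The mean $\bar\varphi\in L^2$ contributes only $O(1)$.

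\paragraph{Part (c).} Suppose that $R^2m(k_R)\to0$ along a sequence with $R=|k_R|\to\infty$. Pass to a subsequence with $k_R/R\to\xi$ and $m\rightharpoonup w$. By \eqref{eq:iter} and Proposition \ref{prop:local}, $Q^nw(\xi)=0$ for all $n\ge5$. Lemma \ref{lem:matrix}(b) gives $Q^2w\equiv0$. Since $w\geq0$, it follows that $w=0$ a.e.

We show that this forces $\chi=0$. Consider the self-adjoint operator
\[
T=\Pi_{B_R}-\Sc^*\Pi_{B_R}\Sc=\Sc^*\Pi_{B_R^c}\Sc-\Pi_{B_R^c}.
\]
The first expression gives $\|Tg\|\le CR\|g\|_{H^{-1}}$, and the second gives $\|Tg\|\le CR^{-1}\|g\|_{H^1}$. Splitting $g$ at frequency $R$, we get $T^2\le CW^2$, where $W$ is the multiplier $\min(|k|/R,R/|k|)$. The square root is operator monotone, so $T\le CW$. By density this inequality of forms extends to $H^{-1/2}$.

With $\tilde\varphi'$ a copy of $\tilde\varphi$ independent of $\Sc$, stationarity gives
\[
\E\|\Pi_{B_R}\eta\|^2=\E\langle T\tilde\varphi',\tilde\varphi'\rangle\le C\sum_kW(k)m(k)\longrightarrow C\int\min(|\xi|,|\xi|^{-1})\,w=0 .
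\]
The left side tends to $\chi>0$, a contradiction. \qed

\section{Sparsity}\label{sec:sparse}

In this section $\kappa=0$, and constants do not depend on $L$ or $\Theta$.

\begin{lemma}\label{lem:cone}
Let $\Theta\ge1$ and $\ell\ne0$. A horizontal shear of any amplitude $L>0$ sends $\ell$ into $\Cc_\Theta$ with probability at most $C(\Theta/L)^{1/2}$. A full cycle satisfies $P(\ell,\Cc_\Theta)\le C(\Theta/L)^\alpha$.
\end{lemma}
\begin{proof}
During a cycle the chain moves $(\ell_1,\ell_2)\to(k_1,\ell_2)\to(k_1,k_2)$. Given $k_1$, at most $3\Theta|k_1|$ values of $k_2$ lie in the cone, and none do if $k_1=0$. Lemma \ref{lem:anti} gives the first claim, and also the second when $\alpha=1/2$.

Let $\alpha=1$. There is $c_1>0$ such that $\T$ splits into finitely many intervals of two kinds. On the first kind $|\psi''|\ge c_1$. On the second, $\psi'$ is monotone and $|\psi'|\ge2c_1$. We may assume that $2\Theta\le c_1L$ and $L\ge1$, since otherwise the claim is trivial. By van der Corput's lemma, each horizontal jump $j=k_2-\ell_2$ with $|j|\le c_1L|k_1|$ has probability
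\[
\Big|\int_\T e^{-2\pi i(jy+Lk_1\psi(y))}\dif y\Big|^2\le\frac C{L|k_1|}.
\]
If $|k_1|\ge|\ell_2|$, landing in the cone requires $|j|\le2\Theta|k_1|$. This has conditional probability at most $C\Theta/L$.

By Lemma \ref{lem:anti}, the event $|k_1|<|\ell_2|$ has probability at most $CL^{-1/2}$. By the first claim it contributes at most $CL^{-1/2}(\Theta/L)^{1/2}\le C\Theta/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(a) Write $\varphi-b_0=\Sc\varphi'$, where $\varphi'$ is stationary and independent of $\Sc$. Let $R'=RL^{\zeta+3}$ and $g=\Pi_{B_{R'}}\varphi'$. Condition on $g$, and use $\|\Pi_{\Cc_\Theta}\Sc g\|\le\|g\|$, \eqref{eq:closure}, Lemma \ref{lem:cone} and \eqref{eq:BC}. This gives
\[
\E\|\Pi_{\Cc_\Theta}\Sc g\|^{2q}\le C(\Theta/L)^\alpha\,\E\|g\|^{2q}\le C(\Theta/L)^\alpha(1+\log_LR)^q .
\]
The norm of $\Sc$ on $H^{-1}$ is at most $CL^2$, so
\[
\|\Pi_{B_R}\Sc(\varphi'-g)\|\le CRL^2\sum_{j\ge0}(2^jR')^{-1}\|\Pi_{B_{2^{j+1}R'}}\varphi'\| .
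\]
By \eqref{eq:BC}, the right side has $L^{2q}(\P)$ norm at most $CL^{-1}(1+\log_LR)^{1/2}$. Since $L^{-2q}\le(\Theta/L)^\alpha$, the first estimate follows.

For a steady source, $b_0$ is the integral over $t\in(0,2)$ of $f$ transported from time $t$ to time $2$. This transport ends with a horizontal shear of amplitude $L\min(1,2-t)$, whose phase is independent of the scalar it acts on. Jensen's inequality and Lemma \ref{lem:cone} give
\[
\E\|\Pi_{\Cc_\Theta}b_0\|^{2q}\le C\int_0^2\Big(\frac\Theta{L\min(1,2-t)}\Big)^{1/2}\dif t\le C(\Theta/L)^{1/2}.
\]

(b) We have $\chi>0$ by Proposition \ref{prop:flux}. Proposition \ref{prop:weaklaw}, which does not use (AP), gives
\[
\sum_{k\in\Cc_\Theta,\ R\le|k|<2R}m(k)\longrightarrow\frac{\chi\log2}\Lambda\int_{S^1\cap\,\Cc_\Theta}\rho ,
\]
and likewise for the full shell. Summing over dyadic shells identifies the limit of the ratio.

Finally, let $\theta$ have density $\rho$ and be independent of $A$. The direction of $A\theta$ also has density $\rho$, and its slope is
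\[
\frac{1}{\theta_1/\theta_2-a_1}-a_2 .
\]
By (ND), $a_1$ falls in any given interval of length $4$ with probability at most $CL^{-1/2}$, which is at most $1/2$ for large $L$. So the first term has modulus less than $1/2$ with probability at least $1/2$. Independently, $\P(|a_2|\le\Theta/2)\ge c(\Theta/L)^\alpha$, because $\psi'$ has a zero of order $1/\alpha$. On the intersection of these two events the slope has modulus less than $\Theta$.
\end{proof}

\end{document}
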